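\documentclass[11pt]{amsart}
\usepackage{amssymb, hyperref, enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\om}{\Omega}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[Directional operators along varieties]{Critical $L^p$ bounds for maximal directional operators along algebraic varieties}
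\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V\subseteq\C^n$ be an algebraic variety of dimension $m$ and degree $d$. We prove that the maximal operator over all tubes of eccentricity $1/\delta$ in $\R^{n+1}$ with directions in $V$ has norm $O(d^{1/(m+1)}\log(1/\delta))$ on $L^{m+1}$. The Lebesgue exponent, the power of $d$ and the power of the logarithm are each optimal. We deduce $L^p$ bounds for the maximal directional Hilbert transform along $N$ directions in general position in $V$. They hold for every $1<p<\infty$ and are attained, up to logarithms, by random sets. The proof rests on the superharmonicity of a quaternionic Monge--Amp\`ere energy, taken relative to a background that encodes the variety.
\end{abstract}
\maketitle

\section{Introduction}
\noindent The size of a maximal directional operator reflects both the number of its directions and the way they are arranged. This article measures the effect of one kind of arrangement, namely that the directions lie on an algebraic variety.

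For $v\in\R^n$ write $\vec v=\langle v,1\rangle\in\R^{n+1}$ and $e_v=\vec v/|\vec v|$. Set
\[
H_vf(x)=\text{p.v.}\,\frac1\pi\int_\R f(x-t\vec v)\,\frac{dt}t,\qquad
M_vf(x)=\sup_{h>0}\frac1{2h}\int_{-h}^h|f(x-t\vec v)|\,dt .
\]
A \emph{direction set} $\om\subseteq\R^n$ gives rise to the maximal directional Hilbert transform $H_\om f=\sup_{v\in\om}|H_vf|$ and to the directional maximal function $M_\om f=\sup_{v\in\om}M_vf$. Replacing segments by the tubes
\[
T_{v,\delta}=\{te_v+u:\ |t|\le1,\ |u|\le\delta\},\qquad 0<\delta\le\tfrac12,
\]
we obtain the Nikodym maximal functions of one length and of all lengths,
\begin{align*}
\cN_{\om,\delta}f(x)&=\sup_{v\in\om}\frac1{|T_{v,\delta}|}\int_{T_{v,\delta}}|f(x+y)|\,dy,\\
\cM_{\om,\delta}f(x)&=\sup_{v\in\om,\ h>0}\frac1{|T_{v,\delta}|}\int_{T_{v,\delta}}|f(x+hy)|\,dy .
\end{align*}

Kim and Pramanik \cite{KP} proved that if $\om$ consists of $N$ points of an $m$-dimensional variety, then $\|H_\om\|_{2\to2}=O(N^{\frac{m-1}{2m}+\epsilon})$. For $m\ge2$ the power of $N$ reflects the fact that $2$ lies below the critical exponent. The basic examples grow like $N^{\alpha(p)}$ on $L^p$, where
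\begin{equation}\label{def-alpha}
\alpha(p)=\max\Bigl(0,\frac{m+1-p}{mp}\Bigr).
\end{equation}
This suggests two questions.
\begin{itemize}
\item \emph{Question 1:} Is $m+1$ the critical exponent for directions in an $m$-dimensional variety, whatever its curvature, singularities and codimension?
\item \emph{Question 2:} For which sets of $N$ such directions is $\|H_\om\|_{p\to p}$ bounded by $N^{\alpha(p)}$, up to logarithms, for all $p$?
\end{itemize}
We answer the first question for tubes, in sharp form, and the second for sets in general position.

\subsection{Main results}
Throughout, $V\subseteq\C^n$ is an algebraic variety whose irreducible components all have dimension $m$, with $1\le m\le n$. Its degree $d$ is the sum of the degrees of the components, and $V(\R)=V\cap\R^n$. We put
\[
L=\log(1/\delta).
\]
Implicit constants depend only on $n$, unless we say otherwise.

\subsubsection{Tubes with directions in a variety}
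\begin{theorem}\label{thm:main}
For every $\om\subseteq V(\R)$ and $0<\delta\le1/2$,
\begin{align}
\|\cN_{\om,\delta}f\|_{L^{m+1}(\R^{n+1})}&\lesssim d^{\frac1{m+1}}L^{\frac m{m+1}}\,\|f\|_{L^{m+1}(\R^{n+1})},\label{single}\\
\|\cM_{\om,\delta}f\|_{L^{m+1}(\R^{n+1})}&\lesssim d^{\frac1{m+1}}L\,\|f\|_{L^{m+1}(\R^{n+1})}.\label{multi}
\end{align}
\end{theorem}

\noindent\emph{Remarks:}
\begin{enumerate}[1.]
\item Let $\om=V(\R)$, and suppose that this set has real dimension $m$. Then both powers of $L$ are attained, and for $p<m+1$ the $L^p$ norms grow like a power of $1/\delta$. For $m<n$ the power of $d$ cannot be lowered. See section \ref{sec:sharp}.
\item The case $V=\C^n$ is the Nikodym maximal conjecture, which follows from the recent manuscript \cite{OAI}. The point of Theorem \ref{thm:main} is that the exponent depends on the dimension of $V$ and not on that of the ambient space.
\end{enumerate}

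\subsubsection{Finite direction sets}
For a finite set $\om$, let
\[
\kappa(\om,\delta)=\max_{|\xi|=1}\#\{v\in\om:\ |\xi\cdot e_v|\le\delta\}
\]
be the largest number of directions lying within $\delta$ of one hyperplane.

\begin{theorem}\label{thm:finite}
Let $\om\subseteq V(\R)$ have cardinality $N\ge2$, let $0<\delta\le1/2$, and put
$\Lambda=d^{\frac1{m+1}}\log(1/\delta)+\kappa(\om,\delta)^{\frac1{m+1}}$. Then for $1<p<\infty$,
\[
\|M_\om\|_{p\to p}\le C_{n,p}\,\Lambda N^{\alpha(p)},\qquad
\|H_\om\|_{p\to p}\le C_{n,p}\,\Lambda N^{\alpha(p)}\log N .
\]
\end{theorem}

\noindent\emph{Remarks:}
\begin{enumerate}[1.]
\item Since $\delta$ enters only through its logarithm, a weak form of general position is enough. If $\kappa(\om,e^{-N^\epsilon})\le N^\epsilon$, then $\Lambda\lesssim_d N^\epsilon$. For random sets $\Lambda=O(\log N)$, and the power $N^{\alpha(p)}$ is attained; see Corollary \ref{cor:random}.
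\item We have not been able to remove $\kappa$. Thus the theorem does not give the expected bound for sets with many directions in a hyperplane, such as Cartesian grids. The critical estimate for \emph{arbitrary} $N$-point sets is not settled here.
\end{enumerate}

\subsubsection{A transport inequality}
Both theorems follow from an estimate for mass moving with velocities in $V$. A \emph{$\delta$-cube} is a cube of the grid $\delta\mathbb Z^n$, and $p_m=1+1/m$ is the exponent dual to $m+1$.

\begin{theorem}\label{thm:transport}
To each member $Q$ of a finite set of $\delta$-cubes in $\R^n$ assign a weight $a_Q\ge0$ and a velocity $v_Q\in V(\R)\cap[-1,1]^n$. Let $\rho_s=\sum_Qa_Q\ind_{Q+sv_Q}$. Then
\begin{equation}\label{transport}
\int_{-1}^1\|\rho_s\|_{p_m}^{p_m}\,ds\lesssim d^{1/m}L\,\|\rho_0\|_{p_m}^{p_m}.
\end{equation}
\end{theorem}

\subsection{Literature review}
In the plane, \eqref{single} is due to C\'ordoba \cite{Cor77}, and Katz \cite{Katz} proved that $\|M_\om\|_{2\to2}\lesssim\log N$ for arbitrary sets. For curves of directions in higher dimensions the critical exponent is still $2$. Tubes were treated in \cite{Cor82}, and $H_\om$ in \cite{CDR,KP}. Di Plinio and Parissis \cite{DP26} recently bounded $M_\om$ on $L^2$ by $C_\epsilon d^{C}N^\epsilon$ for arbitrary subsets of an algebraic curve.

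For $m\ge2$ the theory on general varieties has been an $L^2$ theory. Besides \cite{KP}, we mention the bound $\|\cN_{V(\R),\delta}\|_{2\to2}=O(\delta^{-\frac{m-1}2-\epsilon})$ of \cite{DP21}, and the estimates for finite sets in \cite{Dem,DP21,DP26,Kim}. The survey \cite{DPs} has further references. Kakeya problems on varieties over finite fields are studied in \cite{EOT}.

For unrestricted directions, Wang and Zahl \cite{WZ} proved the Kakeya set conjecture in $\R^3$, and OpenAI \cite{OAI3} the maximal conjecture there. The manuscript \cite{OAI} proves local smoothing for the wave equation in all dimensions; see also the exposition \cite{Wang}. Local smoothing is tied to the full set of directions and to the light cone. To our knowledge, no $L^{m+1}$ estimate with a loss $\delta^{-\epsilon}$ was known for general varieties with $2\le m<n$.

\subsection{Overview of the proof}
We regard the time $s$ as the real part of a quaternion $q$, and lift $\rho_s$ to a density $\mu_q$ on a ball in $\HH^n$. To $\mu_q$ we attach an energy $\cE(q)$ by solving a Monge--Amp\`ere equation. The energy is superharmonic in $q$. It dominates $d^{-1/m}L\|\rho_s\|_{p_m}^{p_m}$ when $q$ is near the complex plane, and is at most a multiple of $L\|\rho_0\|_{p_m}^{p_m}$ at one point near the origin. Potential theory in $\R^4$ compares these values at the cost of one factor $L$.

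The strategy of transferring an estimate from one time to another, by a mean value inequality for a nonlinear energy in an enlarged time variable, is that of \cite{OAI} as described in \cite{Wang}. We claim no credit for it, although we use no statement from those papers. The quaternionic equation and its solvability are due to Alesker \cite{Ale1,Ale2}. Our comparison principle, energy computation and sublevel set estimate are modelled on their complex versions in \cite{BT}, \cite{BB} and \cite{Kol}.

By itself, a Monge--Amp\`ere energy on $\HH^n$ leads to the exponent $1+1/n$. To reach $1+1/m$ we measure it relative to a background $\Psi$ built from equations for $V$. The Hessian of $\Psi$ is very large in the $n-m$ directions normal to $V$, so only $m$ directions respond to the mass. The background moves with $q$, but it is constant along every trajectory, and so superharmonicity survives. The geometry of $V$ then enters through two classical facts: a lower bound for its volume in small balls, and the formula for its total volume in terms of $d$.

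\subsection{Layout of the paper}
Section \ref{sec:examples} contains examples and applications. In section \ref{sec:max} we deduce Theorems \ref{thm:main} and \ref{thm:finite} from Theorem \ref{thm:transport}. Section \ref{sec:energy} establishes the superharmonicity principle, and section \ref{sec:transport} proves Theorem \ref{thm:transport}. Two standard lemmas are proved in Appendix \ref{sec:appendix}.

\section{Examples and applications}\label{sec:examples}
\noindent In this section implicit constants may also depend on $p$ and on the fixed geometric data.

\subsection{Sharpness}\label{sec:sharp}
We use the familiar radial examples; compare \cite{DP21,DPs}.

\begin{lem}\label{lem:lower}
Let $\om$ lie in a fixed bounded set, and suppose that its projection to the first $\ell$ coordinates is $\eta$-dense in a fixed cube $I\subset\R^\ell$. Let $\delta\le\eta$, with $\eta$ small. Then each of $H_\om$, $M_\om$, $\cN_{\om,\delta}$ has $L^p$ norm $\gtrsim\eta^{1-(\ell+1)/p}$. On $L^{\ell+1}$, the norm of $\cN_{\om,\delta}$ is $\gtrsim(\log\frac1\eta)^{\ell/(\ell+1)}$, and the norms of $M_\om$ and $\cM_{\om,\delta}$ are $\gtrsim\log\frac1\eta$.
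\end{lem}
\begin{proof}
Write $X=(x_1,\dots,x_\ell,x_{n+1})$ and let $x''$ denote the other coordinates. For a small constant $c$, let $G$ be the set of $x$ with $|x''|\le1$ and $X=t\langle u,1\rangle$ for some $u\in I$, $0<t<c$. Through each $x\in G$ passes a line with direction in $\om$ that enters $\{|X|\lesssim\eta\}$ at parameter distance $t$. For a large constant $C$ put
\[
f_1=\ind_{\{|X|\le C\eta,\ |x''|\le C\}},\qquad f_2=(\eta+|X|)^{-1}\ind_{\{|X|\le1,\ |x''|\le C\}} .
\]
Then $\|f_1\|_p\sim\eta^{(\ell+1)/p}$ and $\|f_2\|_{\ell+1}^{\ell+1}\sim\log\frac1\eta$. On the part of $G$ where $t\ge c/2$, the three operators applied to $f_1$ are $\gtrsim\eta$, and $\cN_{\om,\delta}f_2\gtrsim\log\frac1\eta$. On the part where $t\ge\eta^{1/2}$, both $M_\om f_2$ and $\cM_{\om,\delta}f_2$ are $\gtrsim|X|^{-1}\log\frac1\eta$. Integration gives the claims.
\end{proof}

If $V(\R)$ has real dimension $m$, then after a permutation of coordinates it contains a graph over a cube in $\R^m$. The lemma with $\ell=m$ and $\eta=\delta$ shows that the exponent $m+1$ and both powers of $L$ in Theorem \ref{thm:main} are optimal. Next let $m<n$ and $V=\C^m\times\{1/d,2/d,\dots,1\}\times\{0\}$. The lemma with $\ell=m+1$ and $\eta=1/d$ gives $\|\cN_{V(\R),\delta}\|_{m+1\to m+1}\gtrsim d^{1/(m+1)}$ for $\delta\le1/d$.

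\subsection{Random direction sets}
\begin{cor}\label{cor:random}
Suppose that $V(\R)$ contains the graph $\{(u,\Gamma(u)):u\in I\}$ of a map that is real analytic near a closed cube $I\subset\R^m$, and that this graph lies in no affine hyperplane. Let $\om$ consist of the points $(u_i,\Gamma(u_i))$, where $u_1,\dots,u_N$ are independent and uniform in $I$. With probability tending to $1$,
\[
\|M_\om\|_{m+1\to m+1}\sim\log N,
\]
and for every $1<p<\infty$,
\[
N^{\alpha(p)}(\log N)^{-1}\lesssim\|H_\om\|_{p\to p}\lesssim N^{\alpha(p)}(\log N)^2 .
\]
\end{cor}
\begin{proof}
For points $v_0,\dots,v_n$ of the graph, $\det(\vec v_0,\dots,\vec v_n)$ is an analytic function on $I^{n+1}$ that is not identically zero. It is therefore $O(\delta)$ only on a set of measure $O(\delta^c)$, for some $c>0$. Hence $\kappa(\om,\delta)\le n$ except with probability $O(N^{n+1}\delta^c)$. Theorem \ref{thm:finite} with $\delta=N^{-(n+2)/c}$ gives the upper bounds. With probability tending to $1$ the $u_i$ are $\eta$-dense in $I$ for some $\eta\sim(\log N/N)^{1/m}$, and Lemma \ref{lem:lower} gives the lower bounds.
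\end{proof}

\subsection{Rational direction sets}
Suppose that the coordinates of the points of $\om\subseteq V(\R)$ are fractions with numerators and denominators bounded by $K\ge2$, and that no affine hyperplane contains more than $\kappa$ of the points. Every nonzero determinant $\det(e_{v_0},\dots,e_{v_n})$ is at least $K^{-C}$ in absolute value, with $C=C(n)$. So for $\delta=K^{-C'}$, directions lying within $\delta$ of one hyperplane span a proper subspace, and $\kappa(\om,\delta)\le\kappa$. Theorem \ref{thm:finite} gives
\[
\|H_\om\|_{m+1\to m+1}\lesssim\bigl(d^{\frac1{m+1}}\log K+\kappa^{\frac1{m+1}}\bigr)\log N .
\]

\subsection{Smooth manifolds of directions}
The explicit dependence on $d$ lets us leave the algebraic setting.

\begin{cor}\label{cor:smooth}
Let $\om$ be a compact subset of an $m$-dimensional $C^\infty$ submanifold of $\R^n$, and let $m+1\le p<\infty$. For every $\epsilon>0$ we have $\|\cM_{\om,\delta}\|_{p\to p}\lesssim_\epsilon\delta^{-\epsilon}$, and for Schwartz functions $f$,
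\[
\Bigl\|\sup_{v\in\om,\ 0<h\le1}\frac1{2h}\int_{-h}^h|f(\cdot-te_v)|\,dt\Bigr\|_p\lesssim_\epsilon\|f\|_{W^{\epsilon,p}} .
\]
\end{cor}
\begin{proof}
Fix a large integer $K$. By Taylor's theorem, $\om$ lies within $\delta$ of a union of $O_K(\delta^{-m/K})$ graphs of polynomial maps of degree at most $K$. This union lies in a variety of dimension $m$ and degree $O_K(\delta^{-m/K})$. Since $T_{v,\delta}\subseteq3T_{v',\delta}$ when $|v-v'|\le\delta$, the first claim follows from \eqref{multi} and interpolation with $L^\infty$.

Now let $f_j$ be the Littlewood--Paley piece of $f$ at frequency $2^j$, $j\ge0$. Then $|f_j|$ is dominated by its convolution with a rapidly decaying kernel of width $2^{-j}$. Its averages along the segments in question are therefore $\lesssim\sum_{i=1}^{j+1}\cM_{\om,2^{-i}}f_j$. Apply the first claim and sum in $j$.
\end{proof}
For algebraic curves and $p=2$, the second estimate is in \cite{DP26}.

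\section{Maximal estimates: Proofs of Theorems \ref{thm:main} and \ref{thm:finite}}\label{sec:max}
\noindent In this section we assume Theorem \ref{thm:transport}. For the positive operators we may take $f\ge0$.

\subsection{Proof of \eqref{single}}
Split the directions into $n+1$ classes according to the largest coordinate of $\vec v$. After a permutation of coordinates, each class consists of directions $\langle v',1\rangle$ with $v'\in V'(\R)\cap[-1,1]^n$. Here $V'$ is the projective closure of $V$ seen in another affine chart, so it has dimension $m$ and degree at most $d$. We may thus assume $\om\subseteq[-1,1]^n$. By scaling we may also replace $T_{v,\delta}$ by $\frac12T_{v,\delta}$.

For a $\delta$-cube $Q\subset\R^n$ put
\[
b_Q=\sup_{v\in\om}\ \delta^{-n}\int_{-1}^1\int_{Q+sv}f(x,s)\,dx\,ds .
\]
For $x\in Q$, the value $\cN_{\om,\delta}f(x,0)$ is at most a constant times the sum of $b_{Q'}$ over the cubes $Q'$ within $O(\delta)$ of $Q$. Choose velocities $v_Q$ that attain at least half of each supremum. For any finitely supported $a_Q\ge0$, H\"older's inequality and \eqref{transport} give
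\[
\delta^n\sum_Qa_Qb_Q\le2\int_{-1}^1\!\int f\rho_s\,dx\,ds\lesssim d^{\frac1{m+1}}L^{\frac m{m+1}}\|\rho_0\|_{p_m}\|f\|_{L^{m+1}(\R^n\times[-1,1])}.
\]
By duality,
\[
\int_{\R^n}\cN_{\om,\delta}f(x,0)^{m+1}\,dx\lesssim dL^m\int_{\R^n\times[-1,1]}f^{m+1}.
\]
Apply this to the translates of $f$ in the last variable and integrate. \qed

\subsection{Proof of \eqref{multi}}
Fix nonnegative Schwartz functions $\phi$ on $\R$ and $\psi$ on $\R^{n+1}$ that are at least $1$ on the unit ball and have Fourier support in the unit ball. Fix a smooth $\Phi$ equal to $1$ for $|\xi|\le2$ and to $0$ for $|\xi|\ge4$. For $j\in\mathbb Z$ let $A_{v,j}$ have multiplier $\widehat\phi(2^j\xi\cdot e_v)$. If $\beta$ is a fixed Schwartz function, the kernel of $A_{v,j}\beta(2^j\delta D)$ is bounded by a constant times
\begin{equation}\label{kernel}
\sum_{i\ge0}2^{-i}\,|2^{i+j}T_{v,\delta}|^{-1}\,\ind_{2^{i+j}T_{v,\delta}} .
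\end{equation}

Let $B_{v,j}=A_{v,j}\widehat\psi(2^j\delta D)$, so that $\cM_{\om,\delta}f\lesssim\sup_{v,j}B_{v,j}f$. We have
\[
B_{v,j}f=B_{v,j}\Phi(2^jD)f+B_{v,j}f_j,\qquad f_j=\bigl(\Phi(2^j\delta D)-\Phi(2^jD)\bigr)f .
\]
The first term is dominated by the Hardy--Littlewood maximal function $Mf$, uniformly in $v$ and $j$. By \eqref{kernel}, \eqref{single} and scaling,
\[
\bigl\|\sup_{v,j}|B_{v,j}f_j|\bigr\|_{m+1}^{m+1}\lesssim dL^m\sum_j\|f_j\|_{m+1}^{m+1}.
\]
The multipliers defining the $f_j$ overlap $O(L)$ times, so $\sum_j\|f_j\|_2^2\lesssim L\|f\|_2^2$. Also $\sup_j\|f_j\|_\infty\lesssim\|f\|_\infty$. By interpolation the last sum is $\lesssim L\|f\|_{m+1}^{m+1}$, which proves \eqref{multi}. \qed

\subsection{Proof of Theorem \ref{thm:finite}}
We have $M_\om f\lesssim\sup_{v,j}A_{v,j}f$. By \eqref{kernel} with $\beta=\Phi$,
\[
M_\om f\lesssim\cM_{\om,\delta}f+\sup_{v\in\om}R_vf,\qquad R_vf=\sup_j\bigl|A_{v,j}\bigl(1-\Phi(2^j\delta D)\bigr)f\bigr| .
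\]
The operators $R_v$ are uniformly bounded on $L^\infty$. They are also uniformly bounded on $L^2$, because $R_vg\lesssim M_v(|g|+Mg)$. The multipliers in $R_v$ are supported in the cone $\{|\xi\cdot e_v|\le\delta|\xi|\}$, and at most $\kappa=\kappa(\om,\delta)$ of these cones contain a given $\xi\neq0$. Plancherel's theorem gives $\sum_v\|R_vf\|_2^2\lesssim\kappa\|f\|_2^2$. By interpolation $\sup_vR_v$ has norm $\lesssim\kappa^{1/(m+1)}$ on $L^{m+1}$. With \eqref{multi} we obtain $\|M_\om\|_{m+1\to m+1}\lesssim\Lambda$.

The operator $M_\om$ is bounded on $L^\infty$ and has weak $(1,1)$ norm $O(N)$. Since $\Lambda\ge1$, Marcinkiewicz interpolation gives the bound for $M_\om$ for all $p$. The bound for $H_\om$ follows from Lemma \ref{lem:hunt}. \qed

\section{The superharmonicity principle}\label{sec:energy}
\subsection{Quaternionic preliminaries}
We view $\HH^\ell$ as a right $\HH$-module with the Euclidean structure of $\R^{4\ell}$, and identify real quadratic forms with symmetric matrices. A form $A$ is \emph{hyperhermitian} if $A(\xi e)=A(\xi)$ for all unit quaternions $e$. Such a form is diagonal in a quaternionic orthonormal basis, with real eigenvalues $\lambda_1,\dots,\lambda_\ell$. Its \emph{rank} is the number of nonzero $\lambda_i$. Its \emph{Moore determinant} $\det A=\prod_i\lambda_i$ is a polynomial of degree $\ell$ in $A$. Let $\cof A$ be the form with the same eigenvectors and with eigenvalues $\prod_{i'\ne i}\lambda_{i'}$.

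The quaternionic Hessian of a real function $u$ is the hyperhermitian form
\[
\cD u(Z)(\xi)=\tfrac14\Delta_q\,u(Z+\xi q)\big|_{q=0},
\]
where $\Delta_q$ is the Laplacian of $\HH=\R^4$. We call $u$ \emph{plurisubharmonic} (psh) if $\cD u\ge0$. We use the following standard facts; see \cite{Ale1}.
\begin{enumerate}[(D1)]
\item If $0\le A\le A'$, then $\det A\le\det A'$.
\item If $\nu$ is a unit vector and $E=(\nu\HH)^\perp$, then $(\cof A)(\nu)=\det(A|_E)$. If moreover $A|_E>0$, then $\det A=\det(A|_E)\cdot\min_{\xi\in E}A(\nu+\xi)$.
\item For smooth $u$ the rows of $\cof\cD u$ are divergence free, and
\[
\frac{d}{dt}\det\cD(u+tw)\Big|_{t=0}=\tfrac14\dv\bigl((\cof\cD u)\nabla w\bigr).
\]
\end{enumerate}
Since (D3) is central, we recall why it holds. In an eigenbasis, the derivative is seen to equal $\frac14\operatorname{tr}((\cof\cD u)\nabla^2w)$, so only the first assertion is at issue. It concerns the $3$-jet of $u$, and so it suffices to take $u=\sum_it_i$ with $t_i=c_ie^{\zeta_i\cdot Z}$. Then $\cD u=\sum t_iA_i$, where $A_i\geq 0$ has range $\zeta_i\HH$. Minors are affine along forms of rank one, so
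\[
\cof\cD u=\sum_{\#I=\ell-1}\Bigl(\prod_{i\in I}t_i\Bigr)\cof\Bigl(\sum_{i\in I}A_i\Bigr).
\]
The cofactor of a singular form annihilates its range. Each cofactor on the right therefore annihilates $\sum_{i\in I}\zeta_i$, and each term is divergence free.

The one substantial result that we import is the following.

\begin{theorem}[Alesker \cite{Ale2}]\label{thm:alesker}
Let $B\subset\HH^n$ be a Euclidean ball, let $\mu\in C^\infty(\overline B)$ be strictly positive, and let $g\in C^\infty(\partial B)$. There is a unique psh function $u\in C^\infty(\overline B)$ with $\det\cD u=\mu$ in $B$ and $u=g$ on $\partial B$.
\end{theorem}
The solution has $\cD u>0$ on $\overline B$, so the linearized equation is uniformly elliptic. By Schauder theory and the implicit function theorem, $u$ depends smoothly on parameters when $\mu$ and $g$ do.

\subsection{Comparison and energy}
\begin{lem}\label{lem:comparison}
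Let $u,u'$ be smooth psh functions on an open set $O$. Suppose that $\{u'\ge u+\eta\}$ is a compact subset of $O$ for each $\eta>0$. Then
\[
\int_{\{u<u'\}}\det\cD u'\le\int_{\{u<u'\}}\det\cD u .
\]
\end{lem}
\begin{proof}
Let $w=u'-u$, and let $h$ be smooth, nondecreasing and zero near $(-\infty,0]$. By (D3),
\[
\int h(w)(\det\cD u'-\det\cD u)=-\frac14\int_0^1\!\!\int h'(w)\,\bigl(\cof\cD(u+tw)\bigr)(\nabla w)\,dZ\,dt\le0 .
\]
Let $h$ increase to $\ind_{(0,\infty)}$.
\end{proof}

Let $B=\{|Z|<R\}\subset\HH^n$. Fix a psh \emph{background} $\Psi\in C^\infty(\overline B)$ with $\det\cD\Psi=0$. For smooth $\mu>0$, Theorem \ref{thm:alesker} provides a unique \emph{potential} $W$ such that
\begin{equation}\label{def-W}
\Psi+W\text{ is psh},\qquad\det\cD(\Psi+W)=\mu,\qquad W|_{\partial B}=0 .
\end{equation}
Comparing $\Psi+W$ with $\Psi$ and with $\Psi+\|\mu\|_\infty^{1/n}(|Z|^2-R^2)$ by Lemma \ref{lem:comparison}, we find
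\begin{equation}\label{W-bounds}
-R^2\|\mu\|_\infty^{1/n}\le W\le0 .
\end{equation}
The \emph{energy of $\mu$ relative to $\Psi$} is
\begin{equation}\label{def-E}
\cE=\int_B|W|\,\mu-\int_0^1\!\!\int_B|W|\det\cD(\Psi+tW)\,dZ\,dt .
\end{equation}

\begin{lem}\label{lem:energy}
We have $4^{-n}\int|W|\mu\le\cE\le\int|W|\mu$.
\end{lem}
\begin{proof}
For $0\le t\le1$ the form $A_t=\cD(\Psi+tW)$ is nonnegative, which gives the upper bound. Put $k(t)=\int|W|\det A_t$. Then $k(0)=0$, $k(1)=\int|W|\mu$, and $\cE=\int_0^1tk'(t)\,dt$. By (D3), $k'(t)=\frac14\int(\cof A_t)(\nabla W)\ge0$.

If $s\in[0,1]$ and $t\in[\frac14,\frac34]$, then $A_s\le4A_t$. By (D1) and (D2) it follows that $k'(s)\le4^{n-1}k'(t)$. Hence $k'\ge4^{1-n}k(1)$ on $[\frac14,\frac34]$, and the lower bound follows.
\end{proof}

\subsection{Densities moving along quaternionic lines}
\begin{prop}\label{prop:super}
Let $U\subseteq\HH$ be open. Let $\Psi\in C^\infty(U\times\overline B)$ be psh as a function on $\HH^{1+n}$, with Hessian of rank at most $n-1$. Let $\mu_q(Z)>0$ be smooth on $U\times\overline B$. Suppose that $\mu_q\,dZ$ is the image, under $(a,b)\mapsto a+bq$, of a fixed finite positive measure $\lambda$ with compact support in $\HH^n\times\HH^n$. Let $\cE(q)$ be the energy of $\mu_q$ relative to $\Psi(q,\cdot)$. Then
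\[
q\longmapsto\cE(q)-\int_B\Psi(q,Z)\,\mu_q(Z)\,dZ
\]
is superharmonic on $U$.
\end{prop}
\begin{proof}
In this proof $\cD$ is the Hessian in $(q,Z)$, and $\cD_Z$ is its restriction to $\{0\}\times\HH^n$. The rank hypothesis gives $\det\cD\Psi=\det\cD_Z\Psi=0$. Let $W(q,\cdot)$ be the potential of $\mu_q$, and let $u=\Psi+W$. This function is smooth on $U\times\overline B$, though it need not be jointly psh. The function in the statement equals $F_1-F_2$, where
\[
F_1(q)=\int_0^1\!\!\int_BW\det\cD_Z(\Psi+tW)\,dZ\,dt,\qquad F_2(q)=\int u(q,a+bq)\,d\lambda(a,b).
\]
It suffices to prove
\begin{equation}\label{sandwich}
\tfrac14\Delta F_1\le\int_B\det\cD u\,dZ\le\tfrac14\Delta F_2 .
\end{equation}

We start with the right inequality. Since $\det\cD_Zu=\mu_q$, (D2) shows that $\cD u((1,b))\ge(\det\cD u)/\mu_q$ for every $b\in\HH^n$. Therefore
\[
\tfrac14\Delta F_2=\int\cD u(q,a+bq)((1,b))\,d\lambda\ge\int_B\frac{\det\cD u}{\mu_q}\,\mu_q\,dZ .
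\]

For the left inequality let $0\le\eta\in C_c^\infty(U)$ and $C_t=\cof\cD(\Psi+tW)$. By (D3), $4\det\cD u=\int_0^1\dv(C_t\nabla W)\,dt$. Let $\nu$ be the outer unit normal of $U\times\partial B$. We integrate by parts twice, using that $C_t$ is divergence free and that $W=0$ on $U\times\partial B$. This gives
\[
4\int_{U\times B}\eta\det\cD u=\int_0^1\Bigl[\int_{U\times B}W\operatorname{tr}(C_t\nabla^2\eta)+\int_{U\times\partial B}\eta\,\partial_\nu W\,C_t(\nu)\Bigr]dt .
\]
By (D2), the restriction of $C_t$ to $\HH\times\{0\}$ is $\det\cD_Z(\Psi+tW)$ times the identity. So the first term contributes $\int F_1\Delta\eta$.

It remains to see that the boundary term is nonnegative. Write $W=w\cdot(|Z|^2-R^2)$ with $w$ smooth. By \eqref{W-bounds} we have $w\ge0$, and so $\partial_\nu W\ge0$. If $\xi\in(\nu\HH)^\perp$, then all the vectors $\xi e$, $e\in\HH$, are tangent to the boundary. At boundary points this gives $\cD W(\xi)=w\,\cD(|Z|^2)(\xi)\ge0$. Thus $\cD(\Psi+tW)\ge0$ on $(\nu\HH)^\perp$, and $C_t(\nu)\ge0$ by (D2). This proves \eqref{sandwich}.
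\end{proof}

\section{Velocities contained in varieties: Proof of Theorem \ref{thm:transport}}\label{sec:transport}
\noindent We make four reductions.
\begin{enumerate}[(a)]
\item \emph{$V$ is irreducible.} In general, assign each cube to a component containing its velocity, and split $\rho_s=\sum_i\rho^i_s$ accordingly. If the components have degrees $d_i$, H\"older's inequality gives $\sum_id_i^{1/(m+1)}\|\rho_0^i\|_{p_m}\le d^{1/(m+1)}\|\rho_0\|_{p_m}$. So the general case follows from the triangle inequality.
\item \emph{All the cubes meet $[0,1]^n$.} The velocities are bounded, so the contributions of different unit cubes have bounded overlap.
\item \emph{$\delta$ is small in terms of $n$.} Otherwise the sets $Q+sv_Q$ have bounded overlap.
\item \emph{$L^m\sum_Qa_Q\le1$.} This is allowed because \eqref{transport} is homogeneous.
\end{enumerate}

\subsection{Algebraic geometry preliminaries}
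Let $k=n-m$. There are polynomials $P=(P_1,\dots,P_k)$ and $S$ on $\C^n$, with $S\not\equiv0$ on $V$, such that
\[
\{P=0,\ S\ne0\}=V\cap\{S\ne0\},\qquad dP\text{ has rank }k\text{ on }\{S\ne0\}.
\]
Indeed, choose $P_i$ vanishing on $V$ with independent differentials at a smooth point. Then $V$ is a component of $\{P=0\}$. Let $S$ be the product of a $k\times k$ minor of $dP$ that is nonzero at that point and a polynomial that vanishes on the other components but not on $V$. We normalize $S$ so that $|S(\omega)|\le1$ for $|\omega|\le\delta^{-4}$.

Write $\cL\phi=(\partial^2\phi/\partial\omega_i\partial\bar\omega_{i'})$ for the complex Hessian, and set
\[
G=\cL|P|^2,\qquad J=\det(dP\,dP^*),\qquad\cF=\cL\log(1+|\omega|^2)\ge(1+|\omega|^2)^{-2}I .
\]
On $\{S\ne0\}$ the form $G$ has kernel $\ker dP$, and $J$ is the product of its nonzero eigenvalues. When $k=0$ we read $P=0$ and $S=J=1$.

We use Lelong's inequality and Wirtinger's degree formula; see \cite{Chi}. With $d\mathrm{vol}$ denoting $2m$-dimensional volume, they state that
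\begin{equation}\label{volume}
\mathrm{vol}(V\cap B(v,\delta))\ge\frac{\pi^m}{m!}\delta^{2m}\quad(v\in V),\qquad
\int_V\det(\cF|_{T_\omega V})\,d\mathrm{vol}=\frac{\pi^m}{m!}\,d .
\end{equation}
The set $V\cap\{S=0\}$ has volume zero. If $F$ is continuous with compact support in $\{S\ne0\}$, and $\beta$ is bounded with compact support in $\C^k$, the coarea formula gives
\begin{equation}\label{coarea}
\lim_{\epsilon\to0}\epsilon^{-2k}\int_{\C^n}F\,\beta(P/\epsilon)\,J\,d\omega=\int_{\C^k}\beta\cdot\int_VF\,d\mathrm{vol}.
\end{equation}

\begin{lem}\label{lem:mass}
Let $\Gamma\subset\{S\ne0\}$ be compact. If $\epsilon$ is small enough, then for all $0<t\le1$,
\[
\int_{\Gamma\cap\{|P|\le3\epsilon\}}\det(\epsilon^{-2}G+t\cF)\,d\omega\lesssim d\,t^m .
\]
\end{lem}
\begin{proof}
Since $G$ has rank $k$, the integrand equals
\[
\epsilon^{-2k}t^m\bigl(J\det(\cF|_{\ker dP})+O_{\Gamma,P}(\epsilon^2)\bigr).
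\]
Also $J$ is bounded below on $\Gamma$. Apply \eqref{coarea} with a cutoff between $0$ and $1$ that equals $1$ on $\Gamma$, and then the second part of \eqref{volume}.
\end{proof}

\subsection{The background and the moving density}
Write $Z=z+\jj y$ with $z,y\in\C^n$, and $q=\sigma+\jj\tau$ with $\sigma,\tau\in\C$. Put
\[
R=200\sqrt n,\qquad r=\delta^8,\qquad U=\{|q|<8,\ \tau\ne0\},\qquad\omega=y/\tau .
\]
For $z_0,\omega_0\in\C^n$ we have
\begin{equation}\label{lines}
z_0+\bar\omega_0q=(z_0+\sigma\bar\omega_0)+\jj\,\tau\omega_0 .
\end{equation}
So $\omega$ is constant, and equal to $\omega_0$, along this quaternionic line.

For complex vectors $a,b$, the $\jj$-component of $(a+\jj b)(\sigma'+\jj\tau')$ is $b\sigma'+\bar a\tau'$. Hence a function $\phi$ of the $\jj$-components alone satisfies
\begin{equation}\label{complex-hessian}
\cD\phi(a+\jj b)=\cL\phi(b)+\cL\phi(\bar a),
\end{equation}
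and $\cD\phi$ has the same eigenvalues as $\cL\phi$. In particular, for fixed $\tau$, a function $\phi(\omega)$ and a scalar $c$,
\begin{equation}\label{change}
\det(\cD_Z\phi+cI)\,dZ=\det(\cL\phi+c|\tau|^2I)\,dz\,d\omega .
\end{equation}
We also note that $\cD_Z|Z|^2=2I$ and $\cD_Z|\re z|^2=\frac12I$.

For a small $\epsilon>0$, to be fixed below, the background is
\[
\Psi(q,Z)=\epsilon^{-2}|P(y/\tau)|^2 .
\]
By \eqref{complex-hessian} it is psh in $(q,Z)$, with Hessian of rank at most $k\le n-1$. It is constant along the lines \eqref{lines}.

Next we choose the density. By \eqref{volume}, for each cube $Q$ there is a smooth $0\le\zeta_Q\le1$ with compact support in $B(v_Q,\delta)\cap\{S\ne0\}$ and $\int_V\zeta_Q\,d\mathrm{vol}\gtrsim\delta^{2m}$. Fix a smooth bump $\beta\geq 0$ supported in the unit ball of $\C^k$. Let $h_Q$ be the multiple of $\zeta_Q\,\beta(P/\epsilon)J$ with integral $1$. By \eqref{coarea}, for small $\epsilon$,
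\begin{equation}\label{h-bound}
0\le h_Q\lesssim\delta^{-2m}\epsilon^{-2k}J .
\end{equation}
Let $0\le g_Q\lesssim1$ be smooth on $\C^n$, with integral $\delta^n$, and supported where $\re z\in\frac12Q$ and $|\im z|\le1$. Here $\frac12Q$ is the concentric cube of half the side. For $0<\theta\le1$ define
\[
\mu_{Q,q}(Z)\,dZ=g_Q(z-\sigma\bar\omega)\,h_Q(\omega)\,dz\,d\omega,\qquad
\mu_q=\theta+\sum_Qa_Q\,\mu_{Q,q}\quad\text{on }\overline B .
\]
Each $\mu_{Q,q}$ has mass $\delta^n$, is supported in $\{|Z|\le R/10\}$, and is carried by the lines \eqref{lines}. The constant $\theta$ is carried by stationary lines. So Proposition \ref{prop:super} applies. Let $W$ be the potential and $\cE_\theta(q)$ the energy of $\mu_q$. Since $\int\Psi\mu_{Q,q}$ does not depend on $q$,
\begin{equation}\label{almost-super}
\cE_\theta(q)-\theta\int_B\Psi(q,Z)\,dZ\quad\text{is superharmonic on }U .
\end{equation}

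Finally we fix $\epsilon$. Choose $\eta>0$ such that $-\eta\log|S|\le1$ on the supports of all the $\zeta_Q$, and let
\[
\Gamma=\{|\omega|\le\delta^{-3},\ |S(\omega)|\ge e^{-6/\eta}\}.
\]
This set does not depend on $\epsilon$. We take $\epsilon$ so small that \eqref{h-bound} holds and Lemma \ref{lem:mass} applies to $\Gamma$. From now on $\cD$ means $\cD_Z$.

\subsection{Ingredients of the proof}
\begin{lem}\label{lem:below}
Let $|\sigma|\le2$, $0<|\tau|\le r$ and $s=\re\sigma$. Then
\[
\cE_\theta(q)\gtrsim d^{-1/m}L\,\|\rho_s\|_{p_m}^{p_m}.
\]
\end{lem}
\begin{proof}
Fix $x\in\R^n$ with $\rho_s(x)>0$. Let $K_x$ be the union of the supports of those $\mu_{Q,q}$ for which $x\in Q+sv_Q$. Then $\mu_q(K_x)\ge\delta^n\rho_s(x)$. On the support of $h_Q$ we have $|\re(\sigma\bar\omega)-sv_Q|\le2\delta$, because $v_Q$ is real. Hence $|\re z-x|\le R\delta$ on $K_x$.

On the open set $O=\{Z\in B:|\omega|<\delta^{-4},\ S(\omega)\ne0\}$ consider
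\[
\varphi=\frac{\log(1+|\omega|^2)}L+\frac{|\re z-x|^2}{R^2\delta^2}+\frac{100|Z|^2}{R^2}+\Psi-\eta\log|S(\omega)| .
\]
The five terms are psh and nonnegative, and each is at most $1$ on $K_x$. The set $\{\varphi\le6\}$ is a compact subset of $O$. On it, $z$ ranges over a set of measure $O(\delta^n)$, and
\[
\omega\in\Gamma,\qquad|P(\omega)|\le3\epsilon,\qquad\cF\ge\delta^{12}I .
\]
The second and third terms of $\varphi$ together have Hessian $cI$ with $c\le\delta^{-2}$, and the last has Hessian zero. On $\{\varphi\le6\}$ we have $c|\tau|^2I\le\delta^{14}I\le L^{-1}\cF$. So for $0<t\le1$, \eqref{change} and Lemma \ref{lem:mass} give
\[
\int_{\{\varphi\le6\}}\det\cD(\Psi+t\varphi)\lesssim\delta^n\int_{\Gamma\cap\{|P|\le3\epsilon\}}\det\Bigl(\epsilon^{-2}G+\frac tL\cF\Bigr)d\omega\lesssim d\,\delta^n\Bigl(\frac tL\Bigr)^m .
\]

Apply Lemma \ref{lem:comparison} on $O$ to $u=\Psi+t(\varphi-6)$ and $u'=\Psi+W$. Since $W\le0$, the set $\{u<u'\}$ lies in $\{\varphi\le6\}$. Since $\varphi\le5$ on $K_x$, it contains $K_x\cap\{W>-t\}$. Thus
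\[
\mu_q\bigl(K_x\cap\{W>-t\}\bigr)\le C_1d\,\delta^n(t/L)^m,\qquad C_1=C_1(n)\ge1 .
\]
Take $t=L\,(\rho_s(x)/(2C_1d))^{1/m}$, which is at most $1$ by (d). Then $W\le-t$ on a subset of $K_x$ of mass at least $\frac12\delta^n\rho_s(x)$. Consequently
\[
\int_{\{|\re z-x|\le R\delta\}}|W|\,\mu_q\gtrsim d^{-1/m}L\,\delta^n\rho_s(x)^{p_m}.
\]
Integrate in $x$ and use Lemma \ref{lem:energy}.
\end{proof}

\begin{lem}\label{lem:above}
At the point $q_0=\jj r$ we have $\limsup_{\theta\to0}\cE_\theta(q_0)\lesssim L\,\|\rho_0\|_{p_m}^{p_m}$.
\end{lem}
\begin{proof}
At $q_0$ we have $\sigma=0$, so the densities $\mu_{Q,q_0}$ have disjoint supports. Let $\nu$ be their sum. We first construct a bounded psh function whose Hessian is large on the support of $\nu$.

Choose a smooth map $b:\R^n\to\R^n$ with $b=v_Q$ on $\frac12Q$ and $|\nabla^ib|\lesssim\delta^{-i}$ for $i=0,1,2$. Put
\[
F(\xi)=(\delta^2+|\xi|^2)^{1/L},\qquad\xi=y/r-b(\re z),\qquad\chi(Z)=F(\xi),
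\]
and write $w=(\delta^2+|\xi|^2)^{1/2}$. On $\overline B$ we have $\delta\le w\lesssim r^{-1}$. Since $\delta^{-1/L}=e$, it follows that $e^{-2}\le\chi\le C_2$ for some $C_2=C_2(n)$. Differentiation gives $|\nabla F|\lesssim w^{-1}$, $|\nabla^2F|\lesssim w^{-2}$, and
\[
\cL F\ge\frac{F}{Lw^2}\cdot\frac{\delta^2+L^{-1}|\xi|^2}{w^2}\,I .
\]
So $\cL F\gtrsim L^{-2}w^{-2}I$ everywhere, and $\cL F\gtrsim L^{-1}\delta^{-2}I$ when $|\xi|\le\delta$.

The second derivatives of $\chi$ in $y$ contribute to $\cD\chi$ the form associated by \eqref{complex-hessian} with $r^{-2}\cL F$. Those that involve $z$ are
\[
O\bigl(r^{-1}\delta^{-1}w^{-2}+\delta^{-2}w^{-2}+\delta^{-2}w^{-1}\bigr)=O\bigl(\delta^6r^{-2}w^{-2}\bigr).
\]
For small $\delta$ they are absorbed by half of the first contribution. Hence $\chi$ is psh on $\overline B$. On the support of $\nu$ we have $|\xi|\le\delta$, and so $\cD\chi\gtrsim L^{-1}\delta^{-2}r^{-2}I$ there. By (D1) and \eqref{change}, on that support and for every $t>0$,
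\[
\det\cD(\Psi+t\chi)\,dZ\gtrsim\epsilon^{-2k}J\,\Bigl(\frac t{L\delta^2}\Bigr)^mdz\,d\omega .
\]
In view of \eqref{h-bound}, this means that $\det\cD(\Psi+t\chi)\gtrsim(t/L)^m\nu$ on $B$.

Now apply Lemma \ref{lem:comparison} on $B$ to $u=\Psi+W$ and $u'=\Psi+t(\chi/C_2-2)$. We have $\{|W|>2t\}\subseteq\{u<u'\}\subseteq\{|W|>t\}$, and therefore
\[
(t/L)^m\,\nu\{|W|>2t\}\lesssim\mu_{q_0}\{|W|>t\}.
\]
Let $Y=\int|W|\mu_{q_0}$. Integrating in $t$ gives $\int|W|^{m+1}\nu\lesssim L^mY$. Since $\|\rho_0\|_{p_m}^{p_m}=\delta^n\sum a_Q^{p_m}$, H\"older's inequality with respect to $\nu$ yields
\[
Y\le\theta\int_B|W|+C\|\rho_0\|_{p_m}(L^mY)^{\frac1{m+1}} .
\]
Hence $Y\lesssim\theta\int_B|W|+L\|\rho_0\|_{p_m}^{p_m}$. By \eqref{W-bounds}, $W$ stays bounded as $\theta\to0$. Lemma \ref{lem:energy} completes the proof.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{thm:transport}}
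By \eqref{W-bounds} and Lemma \ref{lem:energy}, the superharmonic functions \eqref{almost-super} are locally bounded on $U$, uniformly in $\theta$. Along a sequence $\theta\to0$ they therefore converge in $L^1_{\mathrm{loc}}(U)$ to a superharmonic function $E$. We have $E\ge0$, because $\cE_\theta\ge0$.

The mean value inequality and Lemma \ref{lem:above} bound the averages of $E$ over small balls centred at $q_0$. Letting the radius tend to zero gives
\[
E(q_0)\lesssim L\,\|\rho_0\|_{p_m}^{p_m}.
\]
The lower bound of Lemma \ref{lem:below} holds for $E$ almost everywhere on
\[
\Sigma_r=\{|\re\sigma|<1,\ |\im\sigma|<1,\ 0<|\tau|<r\}.
\]
Since $\log(1/r)=8L$, Lemma \ref{lem:potential} now gives
\[
d^{-1/m}L\int_{-1}^1\|\rho_s\|_{p_m}^{p_m}\,ds\lesssim\frac1{|\Sigma_r|}\int_{\Sigma_r}E\lesssim L\,E(q_0)\lesssim L^2\|\rho_0\|_{p_m}^{p_m}.
\]
This is \eqref{transport}. \qed

\appendix
\section{Auxiliary lemmas}\label{sec:appendix}
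\subsection{Potential theory needed in section \ref{sec:transport}}
\begin{lem}\label{lem:potential}
Let $E\ge0$ be superharmonic on $U$, let $0<r\le1/2$, and let $q_0\in U$ with $|q_0|\le1$. Then the mean of $E$ over $\Sigma_r$ is at most $C\log(1/r)E(q_0)$, with $C$ absolute.
\end{lem}
\begin{proof}
We use standard facts from \cite{AG}. The plane $\{\tau=0\}$ has codimension two, so it is polar, and $E$ extends to a nonnegative superharmonic function on $\{|q|<8\}$. By the Riesz decomposition, the extension is a nonnegative harmonic function plus a positive superposition of Green functions $g(\cdot,q')$ of this ball. It suffices to treat these separately.

For the harmonic function, and for $g(\cdot,q')$ with $|q'|\ge4$, the claim follows from Harnack's inequality. For $|q'|<4$ we have $g(q_0,q')\gtrsim1$ and $g(q,q')\lesssim|q-q'|^{-2}$. Integrating first in $\sigma$, we bound the mean of $|q-q'|^{-2}$ over $\Sigma_r$ by
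\[
Cr^{-2}\int_{|\tau|<r}\log\bigl(2+|\tau-\tau'|^{-1}\bigr)\,d\tau\lesssim\log(1/r).\qedhere
\]
\end{proof}

\subsection{Comparison of $H_\om$ with $M_\om$}
The next lemma is known; see \cite{DD,DP26}.
\begin{lem}\label{lem:hunt}
If $\#\om=N\ge2$ and $1<p<\infty$, then $\|H_\om\|_{p\to p}\le C_p\log N\,\|M_\om\|_{p\to p}$.
\end{lem}
\begin{proof}
Let $H_v^*$ be the maximally truncated transform. Hunt's inequality \cite{Hunt}, applied on each line parallel to $\vec v$, states that
\[
|\{H_v^*f>3t,\ M_vf\le\gamma t\}|\le Ce^{-c/\gamma}\,|\{H_v^*f>t\}|,\qquad t,\gamma>0 .
\]
With $\gamma=c/\log N$ we obtain
\[
|\{H_\om f>3t\}|\le|\{M_\om f>\gamma t\}|+\frac CN\sum_{v\in\om}|\{H_v^*f>t\}| .
\]
Integrate against $t^{p-1}dt$, and use that the $H_v^*$ are uniformly bounded on $L^p$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ale1} S. Alesker, \emph{Non-commutative linear algebra and plurisubharmonic functions of quaternionic variables}, Bull. Sci. Math. \textbf{127} (2003), 1--35.
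\bibitem{Ale2} S. Alesker, \emph{Quaternionic Monge--Amp\`ere equations}, J. Geom. Anal. \textbf{13} (2003), 205--238.
\bibitem{AG} D. H. Armitage and S. J. Gardiner, \emph{Classical potential theory}, Springer, 2001.
\bibitem{BT} E. Bedford and B. A. Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. \textbf{149} (1982).
\bibitem{BB} R. Berman and S. Boucksom, \emph{Growth of balls of holomorphic sections and energy at equilibrium}, Invent. Math. \textbf{181} (2010).
\bibitem{Chi} E. M. Chirka, \emph{Complex analytic sets}, Kluwer, 1989.
\bibitem{CDR} M. Christ, J. Duoandikoetxea and J. L. Rubio de Francia, \emph{Maximal operators related to the Radon transform and the Calder\'on--Zygmund method of rotations}, Duke Math. J. \textbf{53} (1986).
\bibitem{Cor77} A. C\'ordoba, \emph{The Kakeya maximal function and the spherical summation multipliers}, Amer. J. Math. \textbf{99} (1977).
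\bibitem{Cor82} A. C\'ordoba, \emph{Geometric Fourier analysis}, Ann. Inst. Fourier \textbf{32} (1982).
\bibitem{Dem} C. Demeter, \emph{$L^2$ bounds for a Kakeya-type maximal operator in $\R^3$}, Bull. Lond. Math. Soc. \textbf{44} (2012).
\bibitem{DD} C. Demeter and F. Di Plinio, \emph{Logarithmic $L^p$ bounds for maximal directional singular integrals in the plane}, J. Geom. Anal. \textbf{24} (2014).
\bibitem{DP21} F. Di Plinio and I. Parissis, \emph{Maximal directional operators along algebraic varieties}, Amer. J. Math. \textbf{143} (2021).
\bibitem{DPs} F. Di Plinio and I. Parissis, \emph{Maximal directional singular integrals}, arXiv:2610.02483.
\bibitem{DP26} F. Di Plinio and I. Parissis, \emph{Directional maximal functions along algebraic curves}, arXiv:2611.15517.
\bibitem{EOT} J. Ellenberg, R. Oberlin and T. Tao, \emph{The Kakeya set and maximal conjectures for algebraic varieties over finite fields}, Mathematika \textbf{56} (2010).
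\bibitem{Hunt} R. A. Hunt, \emph{An estimate of the conjugate function}, Studia Math. \textbf{44} (1972).
\bibitem{Katz} N. H. Katz, \emph{Maximal operators over arbitrary sets of directions}, Duke Math. J. \textbf{97} (1999).
\bibitem{Kim} J. Kim, \emph{Almost-orthogonality principles for certain directional maximal functions}, J. Geom. Anal. \textbf{31} (2021).
\bibitem{KP} J. Kim and M. Pramanik, \emph{$L^2$ bounds for a maximal directional Hilbert transform}, Anal. PDE \textbf{15} (2022).
\bibitem{Kol} S. Ko{\l}odziej, \emph{The complex Monge--Amp\`ere equation}, Acta Math. \textbf{180} (1998).
\bibitem{OAI3} OpenAI, \emph{The Kakeya maximal conjecture in three dimensions}, preprint, September 2026.
\bibitem{OAI} OpenAI, \emph{Local smoothing for the Euclidean wave equation}, preprint, 25 October 2026.
\bibitem{WZ} H. Wang and J. Zahl, \emph{Volume estimates for unions of convex sets, and the Kakeya set conjecture in three dimensions}, arXiv:2502.17655.
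\bibitem{Wang} X. Wang, \emph{OpenAI's proof of the local smoothing conjecture: A harmonic analytic perspective}, arXiv:2611.30274.
\end{thebibliography}
\end{document}
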